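\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\ee}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\OL}{\overline}
\newcommand{\TV}[1]{\|\nabla #1\|_\Om}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Sharp onset and stripe formation in thin ferromagnetic films with perpendicular anisotropy}
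\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional micromagnetic energy of an ultrathin convex film with perpendicular easy axis. We compute its $\Gamma$-limit in the critical regime and show that every shape has a single critical size at which domains appear. Uniformly in the size and shape of the film, we determine the ground state energy with its sharp constant. On large films, minimizers are shown to be locally close to parallel stripes of an explicit width. This replaces the scaling bounds of Brietzke and Kn\"upfer by sharp asymptotics.
\end{abstract}

\tableofcontents

\section{Introduction and statement of main results}

A ferromagnetic film with easy axis normal to its plane can lower its stray field energy by splitting into domains of opposite magnetization. Each domain wall costs exchange and anisotropy energy \cite{HS}. In ultrathin films the two effects cancel to leading order, and the pattern is selected by what remains. Calculations within a one-dimensional ansatz predict stripes whose width is exponentially large in the inverse thickness \cite{KG,BSM}. We derive this prediction, including the prefactor, without any ansatz.

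For a film $D$ of thickness $t$ and a magnetization $M=(M',M_3)$ with $|M|=\chi_D$, the energy relative to the uniform state is
\[
\mathcal E[M]=\int_D\big(d^2|\nabla M|^2+Q|M'|^2\big)+\int_{\R^3}|\cH(M)|^2-\int_{\R^3}|\cH(e_3\chi_D)|^2 .
\]
Here $d$ is the exchange length, $Q>1$ is the fixed quality factor, and $-\cH$ is the orthogonal projection of $L^2(\R^3;\R^3)$ onto gradient fields. Following Brietzke and Kn\"upfer \cite{BK}, set
\[
\La:=\frac{2\pi d}{t}\sqrt{Q-1},\qquad \eps:=\ee^{-\La},\qquad s:=\frac{d}{\eps\sqrt{Q-1}},\qquad \om:=\frac ts=2\pi(Q-1)\frac{\eps}{\La}.
\]
The ultrathin limit is $\eps\to0$. We measure all three coordinates in units of $s$, so that the film becomes $\Om_\om:=\Om\times(0,\om)$. As in \cite{BK}, the base $\Om\subset\R^2$ is always open, bounded and convex. The rescaled energy $E_\eps:=\pi\mathcal E/(st^2)$ of \cite{BK} then reads
\begin{equation}\label{E}
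E_\eps[M]=\frac\pi{\om^2}\Big(\int_{\Om_\om}\big((Q-1)\eps^2|\nabla M|^2+Q|M'|^2\big)+\int_{\R^3}|\cH(M)|^2-\int_{\R^3}|\cH(e_3\chi_{\Om_\om})|^2\Big).
\end{equation}
It is defined on $\cA:=H^1(\Om_\om;\Sp^2)$, with $M$ extended by zero. Minimizers exist by the direct method. We write $\OL M$ for the average of $M$ over the thickness, and $\|F\|^2:=\om^{-1}\int_{\Om_\om}|F|^2$.

The main theorem of \cite{BK} has two parts. First, if $\diam\Om<\frac\pi{2\ee}(1-\frac2\La)$, the uniform states minimize $E_\eps$ among all $M$ with $M=\OL M$. Second, on large films the minimal energy lies between $-\frac{\pi^2\ee}4|\Om|$ and $-c|\Om|$ for some $c>0$, up to boundary effects. We obtain sharp versions of both parts. They involve the constants
\begin{equation}\label{const}
h_*:=\frac{\pi^2}2\ee^{-\gamma}\approx2.77,\qquad \ell_*:=\frac{\ee}{\pi}h_*\approx2.40,
\end{equation}
where $\gamma$ is Euler's constant. Unless stated otherwise, $C$ and $\eps_0$ depend only on $Q$.

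\begin{theorem}[Onset of domain formation]\label{T1}
For every $\Om$ there is $\lambda_c(\Om)\in(0,\infty)$, given by \eqref{lc} below, such that the following holds for the film with base $\lambda\Om$.
\begin{enumerate}
\item Let $\lambda<\lambda_c(\Om)$. For $\eps$ small, depending on $\lambda\Om$ and $Q$, the states $\pm e_3$ are the only minimizers among all $M$ with $M=\OL M$, and
\[
-C\La^{-2}|\p(\lambda\Om)|\le\min_\cA E_\eps\le0 .
\]
Minimizers in $\cA$ approach $\{\pm e_3\}$ as $\eps\to0$.
\item Let $\lambda>\lambda_c(\Om)$. Then $\lim_{\eps\to0}\min_\cA E_\eps<0$, and every limit point of minimizers is nonconstant.
\item With $\width\Om$ the minimal width and $C$ universal,
\[
\lambda_c(\Om)\diam\Om\ge2\pi\ee^{-\gamma},\qquad 2\pi\ee^{-1-\gamma}\le\lambda_c(\Om)\width\Om\le C .
\]
\end{enumerate}
\end{theorem}

So there is no gap between the single-domain and the multidomain range. By (iii), the constant $\frac\pi{2\ee}\approx0.58$ of \cite{BK} improves to $2\pi\ee^{-\gamma}\approx3.53$. Moreover, the onset is governed by the width of the film and not by its diameter.

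\begin{theorem}[Ground state energy]\label{T2}
For all $\eps<\eps_0$ and all $\Om$,
\begin{equation}\label{two}
\Big|\min_\cA E_\eps+\frac2{h_*}|\Om|-\frac12|\p\Om|\ln\Big(1+\frac{|\Om|}{|\p\Om|}\Big)\Big|\le C\Big(\frac{|\Om|}\La+|\p\Om|\Big).
\end{equation}
Furthermore,
\begin{equation}\label{one}
\min_\cA E_\eps\ge-\Big(\frac2{h_*}+\frac C\La\Big)|\Om|-\frac C{\La^2}|\p\Om| .
\end{equation}
\end{theorem}

The constant $\frac{\pi^2\ee}{4}\approx6.71$ is thus replaced by the optimal value $2/h_*=4\ee^\gamma/\pi^2\approx0.72$. The set $\Om$ may depend on $\eps$ in any way, so the theorem also covers the whole supercritical regime.

Let $\cS$ be the set of stripe patterns $x\mapsto\sign\sin\big(\pi(\sigma\cdot x+\tau)/h_*\big)$ with $\sigma\in\Sp^1$ and $\tau\in\R$.

\begin{theorem}[Stripes]\label{T3}
Let $\eps_j\to0$ and $|\p\Om_j|/|\Om_j|\to0$. Let $M_j$ be magnetizations on the films with base $\Om_j$ such that $\limsup_jE_{\eps_j}[M_j]/|\Om_j|\le-2/h_*$. (Minimizers satisfy this.) Then
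\begin{enumerate}
\item $\displaystyle\frac1{|\Om_j|}\int_{\Om_j}|\nabla\OL M_{j,3}|\to\frac2{h_*}$;
\item for every $r>0$,
\[
\frac1{|\Om_j|}\int_{\Om_j}\ \inf_{S\in\cS}\big\|(M_j-Se_3)\chi_{B_r(x)\times\R}\big\|^2\,dx\to0 .
\]
\end{enumerate}
\end{theorem}

In physical units, the stripe width is
\[
h_*s=\frac{\pi^2\ee^{-\gamma}}2\,\frac d{\sqrt{Q-1}}\,\exp\Big(\frac{2\pi d}t\sqrt{Q-1}\Big).
\]

The critical size comes from a sharp interface energy. For $v:\Om\to[-1,1]$ let
\[
N[v]:=\frac18\iint_{\Om\times\Om}\frac{|v(x)-v(y)|^2}{|x-y|^3}\,dx\,dy,
\]
and let $N^{<R}$ and $N^{>R}$ be the parts of this integral with $|x-y|<R$ and $|x-y|>R$. For $u\in BV(\Om;\{\pm1\})$ define
\begin{equation}\label{E0}
E_{0,R}[u]:=\ln\frac{\ell_*}R\,\TV u-N^{>R}[u],\qquad E_0[u]:=\lim_{R\to0}E_{0,R}[u].
\end{equation}
By \eqref{Z} below, $E_{0,R}[u]$ is nonincreasing in $R$. Hence the limit exists in $(-\infty,\infty]$ and equals the supremum over $R$.

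\begin{theorem}[Compactness and $\Gamma$-convergence]\label{T4}
Fix $\Om$ and let $\eps\to0$.
\begin{enumerate}
\item If $\limsup E_\eps[M_\eps]<\infty$, then $\|M_\eps-ue_3\|\to0$ along a subsequence, for some $u\in BV(\Om;\{\pm1\})$.
\item If $\|M_\eps-ue_3\|\to0$ with $u\in BV(\Om;\{\pm1\})$, then $\liminf E_\eps[M_\eps]\ge E_0[u]$.
\item If $E_0[u]<\infty$, there are $M_\eps=\OL M_\eps\in\cA$ with $\|M_\eps-ue_3\|\to0$ and $E_\eps[M_\eps]\to E_0[u]$.
\end{enumerate}
\end{theorem}

The energy of $u(\cdot/\lambda)$ on $\lambda\Om$ equals $\lambda\big(E_0[u]-\TV u\ln\lambda\big)$. We therefore set
\begin{equation}\label{lc}
\ln\lambda_c(\Om):=\inf\Big\{\frac{E_0[u]}{\TV u}\ :\ u\in BV(\Om;\{\pm1\})\text{ nonconstant}\Big\},
\end{equation}
so that $\lambda_c(\lambda\Om)=\lambda_c(\Om)/\lambda$.

\medskip
Kn\"upfer, Muratov and Nolte \cite{KMN} identified the critical scaling for periodic films. They found the $\Gamma$-limit in the subcritical regime and the scaling of the energy in the supercritical regime. Compactness in the critical regime on finite films is due to \cite{BK}. Energies of the type \eqref{E0} were obtained as limits of \emph{sharp interface} models by Muratov and Simon \cite{MS}, Cesaroni and Novaga \cite{CN}, and Kn\"upfer and Shi \cite{KS}; in \cite{KS} stripes are conjectured to be optimal at equal volume fractions. For isotropic power law kernels with faster decay, optimality of stripes near the critical coupling was proved by Daneri and Runa \cite{DR}.

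The closest result on stripes is that of Reggiani \cite{R}. He proves that lamellae minimize the sharp interface Ohta--Kawasaki and Yukawa energies on compatible tori and cubes. His proof splits the kernel into a nonnegative part of finite range and a positive definite part, and classifies the equality cases. The sharp interface step of our proof uses the same method. The kernel in Lemma~\ref{kernel} is a superposition of his Yukawa kernels, and Lemma~\ref{rigid} is a version of his rigidity argument. In one dimension, such kernels are Beurling--Selberg extremal functions \cite{CLV}.

The main new ingredient is Lemma~\ref{interp}, which handles diffuse walls. The interpolation inequality of \cite{KMN,BK} is sharp at order $\La$, whereas the pattern is decided at order one. Lemma~\ref{interp} is sharp at order one, and it holds for all configurations with no assumption on the geometry of the walls.

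Two questions are left open. Theorem~\ref{T3} is local and asymptotic: we do not prove that minimizers on a periodic film are exactly one-dimensional for fixed $\eps>0$. Also, we do not evaluate \eqref{lc} in closed form. We show only that $\inf_\Om\lambda_c(\Om)\width\Om$ lies between $2\pi\ee^{-1-\gamma}\approx1.30$ and $\ell_*\approx2.40$.

\medskip
\textbf{Structure of paper.} Section~\ref{S2} compares $E_\eps$ with a two-dimensional energy. Section~\ref{S3} contains the lower bounds, the compactness statement and the proof of Theorem~\ref{T3}. The constructions in Section~\ref{S4} complete the proofs of Theorems~\ref{T1}, \ref{T2} and~\ref{T4}.

\medskip
\textbf{Notation.} We write $\TV v$ for the total variation of $v$ in $\Om$, $\nabla'$ for the in-plane gradient, $\ln_+:=\max\{\ln,0\}$ and $\hat f(k):=\int f\ee^{-ik\cdot x}dx$. We set $\Om_z:=\Om\cap(\Om-z)$ and $\Delta_zv:=v(\cdot+z)-v$. For $v\in BV(\Om;[-1,1])$ and $\nu\in\Sp^1$,
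\begin{equation}\label{Z}
Z_z[v]:=\int_\Om|z\cdot\nabla v|-\int_{\Om_z}|\Delta_zv|\ge0,\qquad|\Delta_zv|^2\le2|\Delta_zv|,\qquad\int_{\Sp^1}|\sigma\cdot\nu|\,d\sigma=4 .
\end{equation}
The first inequality uses convexity. Convexity also gives
\[
\int_{\Om_z}|\Delta_zv|^2\le|z|^2\int_\Om|\nabla v|^2,\quad|\Om\setminus\Om_z|\le|z||\p\Om|,\quad|\{x\in\Om:\dist(x,\p\Om)<r\}|\le r|\p\Om| .
\]

\section{Dimensional reduction}\label{S2}

For $M\in\cA$ we write $u:=\OL M_3$ and $U:=M-\OL M$, and we set
\[
L_\eps[M]:=\frac\eps2\|\nabla'M\|^2+\frac1{2\eps}\|M'\|^2 .
\]
Since $|M|=1$ and $|\nabla'M_3|\le|M'||\nabla'M|$, we have
\begin{equation}\label{basic}
\begin{gathered}
\TV u\le L_\eps[M],\qquad\int_\Om|\nabla u|^2\le\frac2\eps L_\eps[M],\\
\int_\Om(1-u^2)=\|M-ue_3\|^2=\|M'\|^2+\|U_3\|^2\le2\eps L_\eps[M]+\|U\|^2 .
\end{gathered}
\end{equation}
The kernel $K_\om(z):=2\om^{-2}\big(|z|^{-1}-(|z|^2+\om^2)^{-1/2}\big)$ is positive and satisfies
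\begin{equation}\label{K}
\int_{\R^2}K_\om=\frac{4\pi}\om,\qquad0\le|z|^{-3}-K_\om(z)\le C|z|^{-3}\min\{1,\om^2|z|^{-2}\}.
\end{equation}
Below, $ue_3$ is extended by zero outside $\Om_\om$. The following identity is a variant of the representation in \cite{BK}.

\begin{lemma}[Representation of the energy]\label{rep}
For $M\in\cA$,
\begin{align*}
E_\eps[M]={}&\La L_\eps[M]+\frac{\eps\La}2\|\p_3M\|^2-\frac\pi\om\|U_3\|^2-\frac18\iint_{\Om\times\Om}K_\om(x-y)|u(x)-u(y)|^2\\
&+\frac14\iint_{\Om\times\Om^c}K_\om(x-y)\big(1-u(x)^2\big)+\frac\pi{\om^2}\int_{\R^3}\big(|\cH(M)|^2-|\cH(ue_3)|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
The charges of $ue_3$ are $\pm u$ on the two faces of the film. Hence
\begin{align*}
\frac\pi{\om^2}\int|\cH(ue_3)|^2&=\frac14\iint_{\Om\times\Om}K_\om(x-y)\,u(x)u(y)\\
&=\frac\pi\om\int_\Om u^2-\frac18\iint_{\Om\times\Om}K_\om|u(x)-u(y)|^2-\frac14\iint_{\Om\times\Om^c}K_\om\,u(x)^2 .
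\end{align*}
Subtract the same identity for $u=1$ and insert the result into \eqref{E}. The claim follows from $\pi(Q-1)/\om=\La/(2\eps)$ and the second line of \eqref{basic}.
\end{proof}

\begin{proposition}[Reduction from below]\label{below}
Let $\eps<\eps_0$ and $M\in\cA$. Set $\alpha=0$ if $M=\OL M$ and $\alpha=1$ otherwise. Then
\[
E_\eps[M]\ge\Big(\La-\frac C\La\Big)L_\eps[M]-N[u]+\frac1\eps\|U\|^2-\frac{C\alpha}{\La^2}|\p\Om| .
\]
\end{proposition}

\begin{proof}
Let $\nabla\Phi:=-\cH(ue_3)$. Since $-\cH$ is an orthogonal projection,
\begin{equation}\label{dual}
\int\big(|\cH(M)|^2-|\cH(ue_3)|^2\big)\ge2\int_{\Om_\om}(U+\OL M')\cdot\nabla\Phi .
\end{equation}
For $0<x_3<\om$, the Fourier transform in the plane gives
\[
\widehat{\nabla'\Phi}=\frac{ik}{2|k|}\big(\ee^{-|k|(\om-x_3)}-\ee^{-|k|x_3}\big)\hat u,\qquad\widehat{\p_3\Phi}=\frac12\big(\ee^{-|k|(\om-x_3)}+\ee^{-|k|x_3}\big)\hat u .
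\]
Thus $\nabla'\Phi$ is odd about the midplane, and $\OL M'$ does not contribute to \eqref{dual}. Since $\OL U=0$, we may then replace $\nabla\Phi$ by $V:=\nabla\Phi-ue_3$.

We have $|\hat V|\le C\min\{1,\om|k|\}|\hat u|$. Also, $\min\{1,\om^2|k|^2\}$ is at most a constant times the mean of $|\ee^{ik\cdot z}-1|^2$ over $z\in B_\om$. By Plancherel's identity and \eqref{basic},
\[
\|V\|^2\le C\sup_{|z|\le\om}\int_{\R^2}|\Delta_z(u\chi_\Om)|^2\le C\Big(\om^2\int_\Om|\nabla u|^2+\om|\p\Om|\Big)\le C\om\big(L_\eps[M]+|\p\Om|\big).
\]
Let $\kappa:=\La^2/(4(Q-1))$. Poincar\'e's inequality in $x_3$ gives $\frac{\eps\La}2\|\p_3M\|^2\ge\frac\pi\om\kappa\|U\|^2$. So the second, third and last terms in Lemma~\ref{rep} add up to at least
\[
\frac\pi\om\Big((\kappa-1)\|U\|^2-2\|U\|\|V\|\Big)\ge\frac\pi\om\Big(\frac\kappa2-1\Big)\|U\|^2-\frac{2\pi\alpha}{\om\kappa}\|V\|^2 .
\]
For small $\eps$ we have $\frac\pi\om(\frac\kappa2-1)\ge\frac1\eps$. The fifth term in Lemma~\ref{rep} is nonnegative, and the fourth is at least $-N[u]$ by \eqref{K}.
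\end{proof}

\begin{proposition}[Reduction from above]\label{above}
Let $\eps<\eps_0$ and $M=\OL M\in\cA$. Suppose that $M'=\nabla^\perp\varphi$ in $\Om$ with $|\varphi|\le2\eps$. Then, with $\Sigma:=\{x\in\Om:\dist(x,\p\Om)<\sqrt\eps\}$,
\[
E_\eps[M]\le\Big(\La+\frac C\La\Big)L_\eps[M]-N[u]+C\Big(\frac\La\eps\int_\Sigma|M'|^2+\frac1{\sqrt\eps}\int_\Om|M'|^2+\La\sqrt\eps\,|\p\Om|\Big).
\]
\end{proposition}

\begin{proof}
We use Lemma~\ref{rep} with $U=0$. By \eqref{K} and \eqref{basic}, replacing the fourth term by $-N[u]$ causes an error of at most $C\om\int|\nabla u|^2\le CL_\eps[M]/\La$. For the fifth term we use $1-u^2=|M'|^2$ and
\[
\int_{\Om^c}K_\om(x-y)\,dy\le C\min\{\om^{-1},\dist(x,\p\Om)^{-1}\}.
\]
Since $\nabla'\Phi$ is odd about the midplane, the last term equals $\pi\om^{-2}\int|\cH(M')|^2$. Let $\zeta:=\min\{1,\dist(\cdot,\Om^c)/\sqrt\eps\}$. The field $\nabla^\perp(\zeta\varphi)\chi_{\Om_\om}$ is divergence free in $\R^3$. Hence the last term is at most
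\[
\frac\pi\om\int_\Om|M'-\nabla^\perp(\zeta\varphi)|^2\le\frac{C\La}\eps\Big(\int_\Sigma|M'|^2+\eps|\Sigma|\Big).
\]
Since $|\Sigma|\le\sqrt\eps\,|\p\Om|$, the claim follows.
\end{proof}

\section{Lower bound and compactness}\label{S3}

For $a,b\in(-1,1)$ let $X(a,b):=|\artanh a-\artanh b|$. This is the distance between the levels $a$ and $b$ in the profile $\tanh$. The constant $\ell_*$ arises from the two integrals
\begin{equation}\label{ints}
\frac14\int_{\Sp^1}|\sigma_1|\ln|\sigma_1|\,d\sigma=\ln2-1,\qquad\frac14\int_{-1}^1\int_{-1}^1\ln X\,da\,db=\ln\pi-1-\gamma .
\end{equation}
The first is elementary. For the second, note that if $a$ is uniformly distributed, then $\artanh a$ has characteristic function $\frac{\pi k/2}{\sinh(\pi k/2)}$. Average the identity $\ln X=-\gamma+\int_0^\infty(\chi_{(0,1)}(k)-\cos kX)\frac{dk}k$ over $a$ and $b$. The result is
\[
-\gamma-\lim_{\eta\to0}\Big(\ln\eta+\int_{\pi\eta/2}^\infty\frac{y\,dy}{\sinh^2y}\Big),
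\]
which is evaluated with the antiderivative $\ln\sinh y-y\coth y$.

We also need the function $g_R(\tau):=\int_0^R(r-\tau)_+r^{-2}dr$. It equals $\ln\frac R\tau-1+\frac\tau R$ for $\tau\le R$ and vanishes for $\tau\ge R$. Thus
\begin{equation}\label{g}
\ln\frac R\tau-1\le g_R(\tau)\le\ln\frac R\tau-1+\frac\tau R\qquad\text{for all }\tau>0 .
\end{equation}

\begin{lemma}[Sharp interpolation inequality]\label{interp}
Let $\eps<\eps_0$, $R\ge\sqrt\eps$ and $m\in H^1(\Om;\Sp^2)$. Then, with universal $C$ and $\eps_0$,
\[
N^{<R}[m_3]\le\Big(\ln\frac R{\ell_*\eps}+\frac C\La\Big)\int_\Om\Big(\frac\eps2|\nabla m|^2+\frac{1-m_3^2}{2\eps}\Big).
\]
\end{lemma}

\begin{proof}
Write $u=m_3=\sin\theta$ with $|\theta|\le\frac\pi2$. Since $|\nabla\theta|\le|\nabla m|$, it suffices to prove the bound with the integral replaced by $L:=\int_\Om(\frac\eps2|\nabla\theta|^2+\frac1{2\eps}\cos^2\theta)$. By approximation in $H^1$ we may assume that $\theta\in C^\infty(\OL\Om)$ and $|\theta|<\frac\pi2$ on $\OL\Om$. With $w:=\artanh u$ and $p:=\eps|\nabla w|$,
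\begin{equation}\label{p}
|\nabla u|=\frac{(1-u^2)\,p}\eps,\qquad L-\TV u=\int_\Om\frac{(1-u^2)(p-1)^2}{2\eps}.
\end{equation}
For a quantity $F$ depending on an oriented line, we write $\langle F\rangle:=\frac14\int_{\Sp^1}\int_{\sigma^\perp}F(y+\R\sigma)\,dy\,d\sigma$. Each line meets $\Om$ in an interval, on which a prime denotes the derivative. Let $n_a$ be the number of points of this interval at which $u=a$. By \eqref{Z} and the area formula, for bounded $f$,
\begin{equation}\label{crofton}
\Big\langle\int_{-1}^1f(a)\,n_a\,da\Big\rangle=\int_\Om f(u)|\nabla u| .
\end{equation}

\emph{Step 1: Passages.} Fix a line and levels $a<b$. A \emph{passage} is a compact interval $I$ on the line such that $u=a$ at one endpoint, $u=b$ at the other, and $a<u<b$ in between. Passages have disjoint interiors. Their number $n_{ab}$ satisfies $n_{ab}\le\min\{n_a,n_b\}$ whenever $a$ and $b$ are regular values on the line, hence for almost all $a,b$.

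The square $|u(x+r\sigma)-u(x)|^2$ is twice the area of the set of pairs $a<b$ that lie between the two values. For each such pair, the segment $[x,x+r\sigma]$ contains a passage. The points $x$ for which it contains a given $I$ form a set of length at most $(r-|I|)_+$. In polar coordinates we therefore get
\begin{equation}\label{pass}
N^{<R}[u]\le\Big\langle\iint_{a<b}\sum_Ig_R(|I|)\,da\,db\Big\rangle .
\end{equation}

\emph{Step 2: Localization.} On a passage we have $\int_I|w'|\ge X=X(a,b)$. Jensen's inequality for the convex nondecreasing function $y\mapsto y\ln_+(\La\eps y)$ gives
\[
\ln\frac{\La\eps X}{|I|}\le\frac1X\int_I|w'|\ln_+(\La\eps|w'|).
\]
Together with \eqref{g} this yields
\[
g_R(|I|)\le Y(a,b)+\frac1X\int_I|w'|\ln_+(\La\eps|w'|)+\frac{|I|}R,\qquad Y:=\ln\frac R{\ee\La\eps}-\ln\min\{X,\La\}.
\]
Define
\[
\mu(c):=\frac1{1-c^2}\iint_{a<c<b}\frac{da\,db}{X(a,b)} .
\]
By Fubini's theorem, $\int_{-1}^1\mu=2$. Moreover $\mu\le C$. To see this, assume $c\ge0$ by symmetry, and let $a',c',b'$ be the images of $a,c,b$ under $\artanh$. Then $1-b^2\le4\ee^{-2(b'-c')}(1-c^2)$ and $X\ge(b'-c')^{1/2}(c'-a')^{1/2}$. The bound follows by integrating in $a'$ and $b'$.

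We sum over the passages and integrate in $a,b$. Since $\iint_{a<u<b}da\,db=1-u^2$, \eqref{pass} becomes
\[
N^{<R}[u]\le\Big\langle\iint_{a<b}Yn_{ab}\Big\rangle+\Big\langle\int\mu(u)|u'|\ln_+(\La\eps|w'|)\Big\rangle+\frac\pi{2R}\int_\Om(1-u^2).
\]
The last term is at most $\pi\sqrt\eps\,L$. In the middle term we use
\[
\ln_+(\La\eps|\sigma\cdot\nabla w|)\le\ln_+(\La|\sigma\cdot\nu|)+\ln_+p,\qquad\nu:=\nabla w/|\nabla w| .
\]
By \eqref{ints},
\[
k:=\frac14\int_{\Sp^1}|\sigma_1|\ln_+(\La|\sigma_1|)\,d\sigma=\ln\La+\ln2-1+O(\La^{-1}).
\]
Since $\ln_+p\le|p-1|/\sqrt p$, Young's inequality and \eqref{p} give
\[
\int_\Om\mu(u)|\nabla u|\ln_+p\le\frac\La4\big(L-\TV u\big)+\frac C\La\TV u .
\]
Using \eqref{crofton}, we arrive at
\begin{equation}\label{step2}
N^{<R}[u]\le\Big\langle\iint_{a<b}Yn_{ab}+k\int\mu(a)n_a\,da\Big\rangle+\frac\La4\big(L-\TV u\big)+\frac C\La L .
\end{equation}

\emph{Step 3: Redistribution among the levels.} Different level sets of $u$ may have different lengths. To compare the bracket in \eqref{step2} with $\TV u$, we must therefore give every level the same weight. This is possible because $Y$ is large. Let
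\[
\xi(a):=\frac12\int_{-1}^1Y(a,b)\,db+k\mu(a),\qquad\bar\xi:=\frac12\int_{-1}^1\xi,\qquad A(a,b):=\frac{Y(a,b)+\xi(b)-\xi(a)}2 .
\]
Since $X\ge|a-b|$ and $\mu\le C$, the oscillation of $\xi$ is at most $C\ln\La$. On the other hand, $Y\ge\frac\La2-1-2\ln\La$. Hence $A\ge0$ for small $\eps$. By construction,
\[
A(a,b)+A(b,a)=Y(a,b),\qquad\int_{-1}^1A(a,b)\,db=\bar\xi-k\mu(a).
\]
From $n_{ab}\le\min\{n_a,n_b\}$ we get $Yn_{ab}\le A(a,b)n_a+A(b,a)n_b$. Therefore, on every line,
\[
\iint_{a<b}Yn_{ab}+k\int\mu(a)n_a\,da\le\bar\xi\int n_a\,da .
\]
By \eqref{crofton}, the bracket in \eqref{step2} is at most $\bar\xi\,\TV u$. Since $\iint\ln_+(X/\La)\le\iint X/\La\le C/\La$, \eqref{ints} gives
\[
\bar\xi=\ln\frac R{\ee\La\eps}-(\ln\pi-1-\gamma)+k+O(\La^{-1})=\ln\frac R{\ell_*\eps}+O(\La^{-1}).
\]
In particular $\bar\xi\ge\La/4$. Hence \eqref{step2} yields $N^{<R}[u]\le(\bar\xi+C/\La)L$.
\end{proof}

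\begin{proposition}[Lower bound]\label{master}
For $\eps<\eps_0$, $\sqrt\eps\le R\le1$ and $M\in\cA$, with $\alpha$ as in Proposition~\ref{below},
\[
E_\eps[M]\ge\Big(\ln\frac{\ell_*}R-\frac C\La\Big)L_\eps[M]-N^{>R}[u]+\frac1\eps\|U\|^2-\frac{C\alpha}{\La^2}|\p\Om| .
\]
\end{proposition}

\begin{proof}
By convexity, $N^{<R}[u]$ is at most the average over $x_3$ of $N^{<R}[M_3(\cdot,x_3)]$. Apply Lemma~\ref{interp} to each layer and insert the result into Proposition~\ref{below}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(i) and (ii)]
Take $R=1$ in Proposition~\ref{master}. Since $\ln\ell_*>0$ and $N^{>1}\le\pi|\Om|$, we obtain with \eqref{basic}
\begin{equation}\label{apriori}
\TV u+\frac1\eps\int_\Om(1-u^2)=\TV u+\frac1\eps\|M-ue_3\|^2\le C\big(E_\eps[M]_++|\Om|+|\p\Om|\big).
\end{equation}
Now (i) follows from the compactness of $BV(\Om)$ in $L^1(\Om)$.

For (ii), fix $R\le1$. The functional $N^{>R}$ is continuous in $L^2$, and the total variation is lower semicontinuous. So Proposition~\ref{master} and \eqref{basic} give $\liminf E_\eps[M_\eps]\ge E_{0,R}[u]$. Let $R\to0$.
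\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(i)]
We rename $\lambda\Om$ as $\Om$, so that $E_0[u]>0$ for every nonconstant $u$. Since $E_\eps[\pm e_3]=0$, it suffices to consider families with $E_\eps[M_\eps]\le0$. By Theorem~\ref{T4}(i) and (ii), such a family approaches $\{\pm e_3\}$. In particular $N^{>1}[u_\eps]\to0$. The Poincar\'e--Sobolev inequality gives
\[
N^{>1}[u_\eps]\le C\inf_{c\in\R}\int_\Om|u_\eps-c|^2\le C_\Om\TV{u_\eps}^2 .
\]
Hence $N^{>1}[u_\eps]\le(C_\Om N^{>1}[u_\eps])^{1/2}L_\eps[M_\eps]=o(1)L_\eps[M_\eps]$. Proposition~\ref{master} with $R=1$ now yields
\[
0\ge E_\eps[M_\eps]\ge\big(\ln\ell_*-o(1)\big)L_\eps[M_\eps]-C\alpha\La^{-2}|\p\Om| .
\]
This is the asserted lower bound. If $\alpha=0$, it forces $L_\eps[M_\eps]=0$, that is, $M_\eps=\pm e_3$.
\end{proof}

\begin{lemma}[Narrow films]\label{narrow}
Let $v\in BV(\Om;[-1,1])$ and $R\le D/2$. Then
\[
N^{>R}[v]\le\ln\frac{\ee D}{4R}\,\TV v\ \text{ if }\diam\Om\le D,\qquad N^{>R}[v]\le\ln\frac{\ee^2D}{4R}\,\TV v\ \text{ if }\width\Om\le D .
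\]
\end{lemma}

\begin{proof}
Suppose that the chords of $\Om$ in direction $\sigma$ have length at most $l=l(\sigma)\ge2R$. Within one chord, the segments of length $r$ that contain a given point form a set of measure at most $\min\{r,(l-r)_+\}$. We have
\[
\int_R^\infty\min\{r,(l-r)_+\}\frac{dr}{r^2}=\ln\frac{\ee l}{4R}.
\]
Slicing and \eqref{Z} therefore give
\[
N^{>R}[v]\le\frac14\int_{\Sp^1}\ln\frac{\ee\,l(\sigma)}{4R}\int_\Om|\sigma\cdot\nabla v|\,d\sigma .
\]
In the first case take $l=D$. In the second take $l=D/|\sigma\cdot n|$, where $n$ is the direction of minimal width. By the Hardy--Littlewood rearrangement inequality, $\frac14\int_{\Sp^1}|\sigma\cdot\nu|\ln\frac1{|\sigma\cdot n|}\,d\sigma$ is largest for $\nu\perp n$, where it equals $1$.
\end{proof}

Since $4\ell_*/\ee=2\pi\ee^{-\gamma}$, Lemma~\ref{narrow} and \eqref{lc} give both lower bounds in Theorem~\ref{T1}(iii). Combined with Proposition~\ref{master}, the lemma also gives uniformity in Theorem~\ref{T1}(i). For all films with diameter at most $D<2\pi\ee^{-\gamma}$, or with width at most $D<2\pi\ee^{-1-\gamma}$, the required smallness of $\eps$ depends only on $D$ and $Q$.

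\medskip
We turn to large films. The next lemma adapts the comparison kernel of \cite{R} to the dipolar interaction.

\begin{lemma}[Splitting of the kernel]\label{kernel}
There are radial functions $J$ and $P$ on $\R^2\setminus\{0\}$ with $|z|^{-3}=J(z)+P(z)$ and the following properties.
\begin{enumerate}
\item $J>0$ for $0<|z|<1$, and $J=0$ for $|z|\ge1$.
\item $|P(z)|\le C(1+|\ln|z||)$ for $|z|<1$. In particular $P\in L^1(\R^2)$.
\item $\displaystyle\hat P(k)=4\cos^2\frac{|k|}2\int_0^\infty\frac{\lambda^2\,d\lambda}{(|k|^2+\lambda^2)\cosh^2(\lambda/2)}$. In particular $0\le\hat P\le\hat P(0)=8$.
\item $\displaystyle\frac14\int_{|z|>R}J(z)|z_1|\,dz=\ln\frac\ee{\pi R}+O(R^2)$ for $R\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\in\R\setminus\{0\}$ define
\begin{align*}
J^1(r)&:=\int_0^\infty\frac{\lambda\sinh\big(\lambda(1-|r|)_+\big)}{\cosh^2(\lambda/2)}\,d\lambda,\\
P^1(r)&:=\int_0^\infty\frac{\lambda}{\cosh^2(\lambda/2)}\Big(\ee^{-\lambda|r|}+\frac{\ee^{-\lambda|r-1|}+\ee^{-\lambda|r+1|}}2\Big)d\lambda .
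\end{align*}
The two integrands add up to $2\lambda\ee^{-\lambda|r|}$, so $J^1+P^1=2r^{-2}$. The function $J^1$ has negative derivative on $(0,1)$ and vanishes on $[1,\infty)$. The function $P^1$ is Lipschitz continuous, and its Fourier transform is the expression in (iii).

We use Abel's inversion formula. For $f=J^1$, $P^1$ or $2r^{-2}$, the radial function
\[
z\mapsto-\frac1\pi\int_{|z|}^\infty\frac{f'(r)\,dr}{\sqrt{r^2-|z|^2}}
\]
has integral $f(z_1)$ with respect to $z_2$. For $f=2r^{-2}$ this function is $|z|^{-3}$. Let $J$ and $P$ be the functions obtained from $J^1$ and $P^1$. Then (i) and (ii) follow from the properties just listed, and (iii) follows from $\hat P(k_1,0)=\widehat{P^1}(k_1)$.

For (iv), let
\[
F(r):=\frac12\int_0^\infty\frac{\cosh(\lambda(1-r))}{\cosh^2(\lambda/2)}\,d\lambda=\frac{\pi(1-r)}{\sin\pi r},\qquad0<r\le1 .
\]
Then $J^1=-2F'$, $F(1)=1$ and $F(r)+F(1-r)=\pi/\sin\pi r$. Integration by parts gives
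\[
\frac12\int_0^1rP^1\,dr=\lim_{\eta\to0}\Big(\ln\frac1\eta+\big[rF\big]_\eta^1-\frac\pi2\int_\eta^{1-\eta}\frac{dr}{\sin\pi r}\Big)=\ln\frac\pi2 .
\]
The left side equals $\frac14\int_{|z_1|<1}P|z_1|\,dz$. On $\{|z_1|<1<|z|\}$ we have $P=|z|^{-3}$, and by \eqref{ints} this region contributes $1-\ln2$. Hence $\frac14\int_{B_1}P|z_1|\,dz=\ln\pi-1$. Together with (ii) and $J=|z|^{-3}-P$, this proves (iv).
\end{proof}

For $h>0$ we set $J_h(z):=h^{-3}J(z/h)$ and $P_h(z):=h^{-3}P(z/h)$. Then $J_h+P_h=|z|^{-3}$ and $\hat P_h(k)=h^{-1}\hat P(hk)$. The leading term in (iv) becomes $\ln\frac{\ee h}{\pi R}$.

\begin{lemma}[Boundary term]\label{bdry}
With $r_\Om:=|\Om|/|\p\Om|$,
\[
B(\Om):=\frac14\int_{|z|>1}\frac{|\Om\setminus\Om_z|}{|z|^3}\,dz=\frac12|\p\Om|\ln(1+r_\Om)+O(|\p\Om|).
\]
\end{lemma}

\begin{proof}
Let $z=r\sigma$, and let $\beta(\sigma)\le|\p\Om|$ be the length of the projection of $\Om$ onto $\sigma^\perp$. On this projection, the length $l$ of the chords in direction $\sigma$ is a concave function with maximum at least $r_\Om$. So $l<r$ on a fraction at most $r/r_\Om$ of the projection. Since $|\Om\setminus\Om_z|=\int\min\{r,l\}$, we get
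\[
r\beta(\sigma)\Big(1-\frac r{r_\Om}\Big)\le|\Om\setminus\Om_z|\le\min\{r\beta(\sigma),|\Om|\}.
\]
Split the integral at $r=\max\{1,r_\Om\}$ and use Cauchy's formula $\int_{\Sp^1}\beta=2|\p\Om|$.
\end{proof}

\begin{proposition}[Lower bound for large films]\label{large}
For $\eps<\eps_0$, $h\in[1,4]$ and $M\in\cA$,
\begin{equation}\label{largeeq}
E_\eps[M]\ge\Big(\ln\frac{h_*}h-\frac C\La\Big)\TV u-\frac14\iint_{\Om\times\Om}P_h(x-y)+\mathcal D_h[u]-\frac C{\La^2}|\p\Om|,
\end{equation}
where
\[
\mathcal D_h[u]:=\frac14\iint_{\Om\times\Om}P_h(x-y)u(x)u(y)+\frac14\int_{|z|>\sqrt\eps}J_h(z)Z_z[u]\,dz
\]
is a sum of two nonnegative terms. Furthermore,
\begin{equation}\label{PP}
\frac14\iint_{\Om\times\Om}P_h\le\frac2h|\Om|,\qquad\frac14\iint_{\Om\times\Om}P_h=\frac2h|\Om|-B(\Om)+O(|\p\Om|).
\end{equation}
\end{proposition}

\begin{proof}
Let $R=\sqrt\eps$. We split the kernel in $N^{>R}[u]$ into $J_h+P_h$. By \eqref{Z} and Lemma~\ref{kernel}(iv), the part with $J_h$ is at most
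\[
\Big(\ln\frac{\ee h}{\pi R}+C\eps\Big)\TV u-\frac14\int_{|z|>R}J_hZ_z[u]\,dz .
\]
In the part with $P_h$ we remove the restriction $|x-y|>R$. By Lemma~\ref{kernel}(ii), this changes it by at most $C\eps\TV u$. Expanding the square, we find that this part is at most
\[
\frac14\iint_{\Om\times\Om}P_h-\frac14\iint_{\Om\times\Om}P_h\,u(x)u(y)+C\int_\Om(1-u^2)+C\eps\TV u .
\]
Insert both bounds into Proposition~\ref{master}. By \eqref{basic}, the term $C\int(1-u^2)$ is absorbed by the terms with $L_\eps[M]$ and $\|U\|^2$. After that, $L_\eps[M]$ can be replaced by $\TV u$. Since $\ell_*=\ee h_*/\pi$, we obtain \eqref{largeeq}.

The first term of $\mathcal D_h$ is nonnegative, and the first statement in \eqref{PP} holds, by Plancherel's identity and $0\le\hat P_h\le8/h$. The second statement in \eqref{PP} follows from
\[
\iint_{\Om\times\Om}P_h=\frac8h|\Om|-\int P_h(z)|\Om\setminus\Om_z|\,dz,
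\]
because $P_h=|z|^{-3}$ for $|z|\ge h$.
\end{proof}

Choose $h=h_*\ee^{-C/\La}$, so that the first term in \eqref{largeeq} vanishes. With \eqref{PP} and Lemma~\ref{bdry}, this proves \eqref{one} and the lower bound in \eqref{two}.

\medskip
It remains to study the case in which $\mathcal D_{h_*}$ is small. For $z\in\R^2$ and $\tau\in[0,1]$ let
\[
T_{z,\tau}[u](x):=|u(x+\tau z)-u(x)|+|u(x+z)-u(x+\tau z)|-|u(x+z)-u(x)|\ge0 .
\]
By \eqref{Z}, $\int_{\Om_z}T_{z,\tau}[u]\le Z_z[u]$. Let $G$ be the Schwartz function on $\R^2$ with $\hat G(k)=\cos(h_*|k|/2)\,\ee^{-|k|^2}$. Lemma~\ref{kernel}(iii) gives $\hat G^2\le C\hat P_{h_*}$.

\begin{lemma}[Rigidity]\label{rigid}
Let $u:\R^2\to\{\pm1\}$ be measurable with $G*u=0$. Suppose that $T_{z,\tau}[u](x)=0$ for almost all $(x,z,\tau)$ with $|z|<h_*$. Then $u\in\cS$.
\end{lemma}

\begin{proof}
Translations are continuous in $L^1_{\rm loc}$. Hence $T_{z,\tau}[u]=0$ almost everywhere for \emph{every} $|z|<h_*$ and $\tau\in[0,1]$. It follows that if $x$ and $x+z$ are points of density one of $\{u=1\}$, then so is $x+\tau z$. The same is true for $\{u=-1\}$.

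In an open disc of diameter $h_*$, the two sets of density points are therefore convex. They are disjoint and cover the disc up to a null set. So in every such disc, $u$ is either constant or jumps across a single chord. By using overlapping discs, each chord extends to a complete line. No disc meets two of these lines. Hence the lines are parallel, at mutual distances at least $h_*$.

Thus $u(x)=f(\sigma\cdot x)$, where the jumps of $f$ are at least $h_*$ apart. The condition $G*u=0$ says that a Gaussian convolution of $f(\cdot+h_*/2)+f(\cdot-h_*/2)$ vanishes. Therefore $f(\cdot+h_*)=-f$. So $f$ has jumps, and they form a translate of $h_*\mathbb Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $u_j:=\OL M_{j,3}$, extended by zero. By \eqref{apriori},
\begin{equation}\label{ap2}
\int_{\Om_j}|\nabla u_j|\le C|\Om_j|,\qquad\int_{\Om_j}(1-u_j^2)=\|M_j-u_je_3\|^2\le C\eps_j|\Om_j| .
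\end{equation}
Proposition~\ref{large} then gives, for every $h\in[1,4]$,
\[
\limsup_{j\to\infty}\frac1{|\Om_j|}\Big(\ln\frac{h_*}h\int_{\Om_j}|\nabla u_j|+\mathcal D_h[u_j]\Big)\le\frac2h-\frac2{h_*}.
\]
Dropping $\mathcal D_h$ and letting $h\to h_*$ from either side proves (i).

The choice $h=h_*$ gives $\mathcal D_{h_*}[u_j]=o(|\Om_j|)$. Hence the nonnegative functions
\[
f_j(x):=|G*u_j|^2(x)+1-u_j(x)^2+\int_{|z|>\sqrt{\eps_j}}\int_0^1J_{h_*}(z)\,T_{z,\tau}[u_j](x)\,\chi_{\Om_j}(x+z)\,d\tau\,dz
\]
satisfy $\int_{\Om_j}f_j=o(|\Om_j|)$.

By \eqref{ap2}, it suffices to prove (ii) with $u_je_3$ in place of $M_j$. Suppose that this fails. Then there are $\eta>0$ and a subsequence for which the infimum in (ii) is at least $\eta$ on a set of measure at least $\eta|\Om_j|$. By Fubini's theorem and Chebyshev's inequality, this set contains points $x_j$ with $\dist(x_j,\p\Om_j)\to\infty$ and
\[
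\int_{\Om_j}\ee^{-|y-x_j|}f_j(y)\,dy\to0,\qquad\sup_j\int_{\Om_j}\ee^{-|y-x_j|}|\nabla u_j(y)|\,dy<\infty .
\]
A subsequence of $u_j(x_j+\cdot)$ converges almost everywhere and in $L^2_{\rm loc}(\R^2)$ to a function $u$. By Fatou's lemma and Lemma~\ref{kernel}(i), $u$ satisfies the assumptions of Lemma~\ref{rigid}. Hence $u\in\cS$. Since $\cS$ is invariant under translations, this contradicts the choice of $x_j$.
\end{proof}

\section{Proof of upper bound}\label{S4}

We use the truncated wall profile of \cite{KMN,BK}. Let $\theta_\eps(r):=c_\eps\arcsin\tanh(r/\eps)$ for $|r|\le\sqrt\eps$, and $\theta_\eps(r):=\frac\pi2\sign r$ otherwise. The constant $c_\eps=1+O(\ee^{-1/\sqrt\eps})$ is chosen so that $\theta_\eps$ is continuous. Then $0\le\cos\theta_\eps(r)\le1/\cosh(r/\eps)$, and $\sin\theta_\eps-\tanh(\cdot/\eps)$ is smaller in $H^1(\R)$ than any power of $\eps$. Moreover,
\begin{equation}\label{prof}
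\int_\R\Big(\frac\eps2\theta_\eps'^2+\frac{\cos^2\theta_\eps}{2\eps}\Big)=2+O(\eps),\qquad\int_\R|\sin\theta_\eps-\sign|\le C\eps .
\end{equation}
Given the signed distance function $\rho$ of a set with smooth boundary, we take the Bloch wall
\begin{equation}\label{bloch}
M_\eps:=\big(\cos\theta_\eps(\rho)\,\nabla^\perp\rho,\ \sin\theta_\eps(\rho)\big).
\end{equation}
Then $M_\eps'=\nabla^\perp\varphi$ with $\varphi=\int_0^\rho\cos\theta_\eps$ and $|\varphi|\le2\eps$. So Proposition~\ref{above} applies.

The short range energy of a straight wall, per unit length, is
\[
n(T):=\frac18\int_{|z|<T}\int_\R\frac{|\tanh(r+z_1)-\tanh r|^2}{|z|^3}\,dr\,dz .
\]
Since $\tanh$ is monotone, the count leading to \eqref{pass} is exact. With \eqref{g} and \eqref{ints} it gives
\begin{equation}\label{nT}
n(T)=\frac14\int_{\Sp^1}|\sigma_1|\iint_{a<b}g_T\Big(\frac{X(a,b)}{|\sigma_1|}\Big)\,da\,db\,d\sigma\ge2\ln\frac T{\ell_*}.
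\end{equation}

\begin{proposition}[Stripe construction]\label{stripes}
For all $\eps<\eps_0$ and all $\Om$,
\[
\min_\cA E_\eps\le-\frac2{h_*}|\Om|+B(\Om)+C\Big(\frac{|\Om|}\La+|\p\Om|\Big).
\]
\end{proposition}

\begin{proof}
Write $h=h_*$. Let $\rho_0(r):=\dist(r,h\mathbb Z)\sign\sin(\pi r/h)$, $f_\eps:=\sin\theta_\eps(\rho_0)$ and $f_0:=\sign\rho_0$. We use \eqref{bloch} with $\rho(x)=\rho_0(\sigma\cdot x+\tau)$, and average the energy over $\sigma\in\Sp^1$ and $\tau\in(0,2h)$.

By \eqref{prof}, the mean of $L_\eps[M_\eps]$ is $(\frac2h+O(\eps))|\Om|$. The mean of $|M_\eps'|^2$ is at most $C\eps$ at every point. So Proposition~\ref{above} gives
\begin{equation}\label{avg}
\min_\cA E_\eps\le\frac{2\La}h|\Om|-\frac18\int_{\R^2}\frac{\bar q_\eps(|z|)}{|z|^3}\big(|\Om|-|\Om\setminus\Om_z|\big)\,dz+C\Big(\frac{|\Om|}\La+|\p\Om|\Big).
\end{equation}
Here $q_\eps(r)$ is the mean of $|f_\eps(\cdot+r)-f_\eps|^2$ over a period, and $\bar q_\eps(r)$ is the mean of $q_\eps(r\sigma_1)$ over $\sigma\in\Sp^1$. We define $q_0$ in the same way.

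\emph{Step 1: Bulk term.} We split the integral of $|z|^{-3}q_\eps(z_1)$ at $R=\La\eps$. For $|z|<R$ different walls do not interact, so \eqref{nT} gives
\[
\frac18\int_{|z|<R}\frac{q_\eps(z_1)}{|z|^3}\,dz=\frac{n(\La)}h+O(\eps)\ge\frac2h\ln\frac\La{\ell_*}-C\eps .
\]
For $|z|>R$ we replace $q_\eps$ by $q_0$. Since $|q_\eps-q_0|\le C\eps$, the error is at most $C/\La$. We have $q_0(r)=4|r|/h$ for $|r|\le h$. So Lemma~\ref{kernel}(iv) gives
\[
\frac18\int_{|z|>R}J_h\,q_0(z_1)\,dz=\frac2h\ln\frac{\ell_*}R+O(R^2).
\]
The frequencies of $f_0$ are odd multiples of $\pi/h$, and $\hat P_h$ vanishes at these. Hence
\[
\frac18\int_{|z|>R}P_h\,q_0(z_1)\,dz=\frac14\hat P_h(0)+O(R^2)=\frac2h+O(R^2).
\]
Adding the three contributions, we get
\[
\frac18\int_{\R^2}\frac{\bar q_\eps(|z|)}{|z|^3}\,dz\ge\frac2h(\La+1)-\frac C\La .
\]

\emph{Step 2: Boundary term.} We have $\bar q_\eps(r)\le Cr$ and $\bar q_\eps(r)\le2+Cr^{-1/2}$. For the second bound, expand $f_\eps$ in a Fourier series. It has mean zero and mean square at most one, and the average of $\cos(k\sigma_1)$ over $\Sp^1$ is $O(|k|^{-1/2})$. With $|\Om\setminus\Om_z|\le|z||\p\Om|$ we obtain
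\[
\frac18\int_{\R^2}\frac{\bar q_\eps(|z|)}{|z|^3}|\Om\setminus\Om_z|\,dz\le B(\Om)+C|\p\Om| .
\]
Inserting both steps into \eqref{avg} proves the claim.
\end{proof}

Together with Lemma~\ref{bdry}, this completes the proof of Theorem~\ref{T2}.

\medskip
We now fix $\Om$ and construct recovery sequences. In the next two proofs, constants may also depend on $\Om$ and $u$. We call $u$ \emph{regular} if it is the restriction to $\Om$ of $\sign\rho$, where $\rho$ is the signed distance function of a set whose boundary $\Gamma$ is a compact smooth curve (possibly disconnected or empty), and
\begin{equation}\label{reg}
\int_\Gamma\dist(x,\p\Om)^{-1/2}\,ds(x)<\infty .
\end{equation}

\begin{lemma}[Density in energy]\label{dense}
If $E_0[u]<\infty$, there are regular $u_\delta$ with $u_\delta\to u$ in $L^1(\Om)$ and $\limsup_{\delta\to0}E_0[u_\delta]\le E_0[u]$.
\end{lemma}

\begin{proof}
Extend $u$ by zero and fix a probability density $\eta\in C_c^\infty(\Om)$. For $0<\delta<\frac12$ let
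\[
v_\delta(x):=\int\eta(y)\,u\big((1-\delta)x+\delta y\big)\,dy .
\]
Then $v_\delta\in C_c^\infty(\R^2;[-1,1])$. For $x\in\Om$, convexity ensures that only values of $u$ inside $\Om$ enter. Hence, for all $\zeta\in\R^2$,
\begin{equation}\label{moll}
\begin{gathered}
\int_\Om|\zeta\cdot\nabla v_\delta|\le\frac1{1-\delta}\int_\Om|\zeta\cdot\nabla u|,\qquad\int_\Om|v_\delta-u|\le C\delta,\\
\|\nabla v_\delta\|_{L^\infty}+\int_\Om|\nabla^2v_\delta|\le\frac C\delta .
\end{gathered}
\end{equation}
For $a\in(-1,1)$ let $u^a:=\sign(v_\delta-a)$. The coarea formula and monotone convergence give, for every $R>0$,
\[
\frac12\int_{-1}^1E_0[u^a]\,da=\ln\frac{\ell_*}R\,\TV{v_\delta}-\frac14\int_{|z|>R}\int_{\Om_z}\frac{|\Delta_zv_\delta|}{|z|^3}\,dx\,dz+\frac14\int_{|z|<R}\frac{Z_z[v_\delta]}{|z|^3}\,dz .
\]
Take $R=T\delta$ with $T$ fixed. By \eqref{moll}, the first two terms add up to at most $E_{0,R}[u]+C/T+o(1)$ as $\delta\to0$. Recall that $E_{0,R}[u]\le E_0[u]$. The third term equals
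\[
\frac14\int_{|\zeta|<T}|\zeta|^{-3}\,\delta^{-1}Z_{\delta\zeta}[v_\delta]\,d\zeta .
\]
Taylor's formula on $\Om_z$, the bound on $|\Om\setminus\Om_z|$ and \eqref{moll} give $0\le\delta^{-1}Z_{\delta\zeta}[v_\delta]\le C|\zeta|^2$. Moreover, $\delta^{-1}\Delta_{\delta\zeta}v_\delta\to\zeta\cdot\nabla u$ in the sense of distributions on $\Om$. By lower semicontinuity and the first bound in \eqref{moll}, it follows that $\delta^{-1}Z_{\delta\zeta}[v_\delta]\to0$ for each $\zeta$. So the third term tends to zero by dominated convergence.

We also have $\frac12\int_{-1}^1\|u^a-u\|_{L^1(\Om)}\,da=\|v_\delta-u\|_{L^1(\Om)}\le C\delta$. Letting $T\to\infty$, we conclude that
\[
\limsup_{\delta\to0}\frac12\int_{-1}^1\Big(E_0[u^a]+\delta^{-1/2}\|u^a-u\|_{L^1(\Om)}\Big)da\le E_0[u].
\]
For almost every $a$ the function $u^a$ is regular. This follows from Sard's theorem and the coarea formula, since $|\nabla v_\delta|\dist(\cdot,\p\Om)^{-1/2}$ is integrable. Choose such a level at which the integrand does not exceed its mean by more than $\delta$, and set $u_\delta:=u^a$. Since $E_0\ge E_{0,1}\ge-\pi|\Om|$, both assertions follow.
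\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(iii)]
By Lemma~\ref{dense}, part (ii) and a diagonal argument, it suffices to prove $\limsup E_\eps[M_\eps]\le E_0[u]$ for regular $u$. Let $M_\eps$ be given by \eqref{bloch} and let $u_\eps:=M_{\eps,3}$. Let $l$ be the length of $\Gamma\cap\Om$, so that $\TV u=2l$. By \eqref{reg}, the part of $\Gamma$ within distance $2\sqrt\eps$ of $\p\Om$ has length $O(\eps^{1/4})$.

We use normal coordinates $x=y+r\nu(y)$ with $y\in\Gamma$, $\nu=\nabla\rho$ and $|r|<\sqrt\eps$. Their Jacobian is $1+O(\sqrt\eps)$, and $|\nabla M_\eps|^2=\theta_\eps'(\rho)^2+\cos^2\theta_\eps(\rho)|\nabla^2\rho|^2$. With \eqref{prof} we get
\[
L_\eps[M_\eps]\le2l+C\eps^{1/4},\qquad\int_\Sigma|M_\eps'|^2\le C\eps^{5/4},\qquad\int_\Om\big(|M_\eps'|^2+|u_\eps-u|\big)\le C\eps .
\]
In particular $\|M_\eps-ue_3\|\to0$, and Proposition~\ref{above} yields
\[
E_\eps[M_\eps]\le2l\La-N[u_\eps]+o(1).
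\]
Fix $T>0$. The $L^1$ bound gives $N^{>T\eps}[u_\eps]\ge N^{>T\eps}[u]-C/T$. In $N^{<T\eps}[u_\eps]$ we substitute $x=y+\eps r\nu(y)$ and $z=\eps\zeta$. For fixed $y\in\Gamma\cap\Om$, $r$ and $\zeta$, both $x$ and $x+z$ lie in $\Om$ when $\eps$ is small, and
\[
\Delta_zu_\eps(x)\to\tanh(r+\zeta\cdot\nu(y))-\tanh r .
\]
By Fatou's lemma and \eqref{nT}, $\liminf N^{<T\eps}[u_\eps]\ge l\,n(T)\ge2l\ln(T/\ell_*)$. Altogether,
\[
E_\eps[M_\eps]\le2l\ln\frac{\ell_*}{T\eps}-N^{>T\eps}[u]+\frac CT+o(1)\le E_0[u]+\frac CT+o(1).
\]
Let $\eps\to0$ and then $T\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T1}]
By Theorem~\ref{T4}, $\min E_\eps\to\min E_0$, and limit points of minimizers of $E_\eps$ minimize $E_0$. If $\lambda>\lambda_c(\Om)$, then $\min E_0<0$ on $\lambda\Om$ by \eqref{lc}. Since constants have zero energy, this proves (ii).

The functional $E_0$ does not depend on $Q$. Letting $\eps\to0$ in \eqref{two} with $Q=2$ therefore gives
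\[
\min E_0\le|\p\Om|\Big(-\frac2{h_*}r_\Om+\frac12\ln(1+r_\Om)+C\Big)
\]
with universal $C$. Hence $\lambda_c(\Om)<1$ whenever $r_\Om$ exceeds a universal constant. For a planar convex set, $r_\Om$ is at least half the inradius, and the inradius is at least one third of the width. By scaling, $\lambda_c(\Om)\width\Om\le C$. This is the remaining bound in (iii), and it also shows that $\lambda_c(\Om)$ is finite.
\end{proof}

Finally, we justify the upper bound $\ell_*$ for $\inf_\Om\lambda_c(\Om)\width\Om$ stated in the introduction. Let $\Om=(-n,n)\times(0,D)$ and $u=\sign x_1$, so that $\TV u=2D$. As $n\to\infty$, uniformly in $R$,
\[
N^{>R}[u]\to\frac12\int_{|z|>R}\frac{|z_1|\,(D-|z_2|)_+}{|z|^3}\,dz=2D\ln\frac DR+O(R).
\]
Hence $E_0[u]/\TV u\to\ln(\ell_*/D)$, and \eqref{lc} gives $\limsup_{n\to\infty}\lambda_c(\Om)\,D\le\ell_*$.

\end{document}
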